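\documentclass[a4paper,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\MJ}{\mathcal{J}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}

\begin{document}

\title[Julia sets and carpet limit sets]{Local quasiconformal inequivalence of Julia sets and carpet limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare Julia sets of rational maps with limit sets of finitely generated Kleinian groups. If the limit set is a Sierpi\'nski carpet, we prove that none of its open pieces is quasiconformally equivalent to an open piece of a Julia set. The rational map is arbitrary, and the group may have parabolic elements and degenerate ends. This settles the carpet case of a conjecture of Lodge, Lyubich, Merenkov and Mukherjee, in a local form previously known for postcritically finite maps and convex cocompact groups. For geometrically finite groups we obtain the same conclusion whenever the limit set contains a carpet and is not the whole sphere.
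\end{abstract}

\subjclass[2020]{Primary: 37F10; Secondary: 30F40, 30L10}
\keywords{Sierpi\'nski carpet; Julia sets; Kleinian groups; quasiconformal rigidity}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Julia sets versus limit sets}

Let $X$ and $Y$ be compact subsets of $\EC$. A \emph{local equivalence} from $X$ to $Y$ is a quasiconformal embedding $\xi:U\to\EC$ of an open set $U$ meeting $X$ such that
\[
\xi(U\cap X)=\xi(U)\cap Y .
\]
It is \emph{global} if $U=\EC$. Rational maps and Kleinian groups both produce fractal subsets of the sphere, and one would like to know when such maps can tell the two kinds apart.

Lodge, Lyubich, Merenkov and Mukherjee \cite{LLMM23} conjectured that a connected Julia set is never globally equivalent to a limit set, unless it is homeomorphic to the circle or the sphere. Luo and Zhang \cite{LZ24} verified this for the Apollonian gasket, and for quadratic maps against geometrically finite gasket limit sets. In full generality the conjecture is false: Luo, Mj and Mukherjee \cite{LMM26} found limit sets which are globally equivalent to the Julia set of $z^2-3/4$. Earlier, Luo and Ntalampekos \cite{LN24} had constructed local equivalences between a gasket Julia set and a gasket limit set. The sets in these examples can be cut into pieces along finitely many points.

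A \emph{Sierpi\'nski carpet}, or \emph{carpet}, admits no such cuts. By \cite{Why58}, the carpets in $\EC$ are the nowhere dense sets obtained by removing a sequence of Jordan domains with disjoint closures and with diameters tending to zero. Bonk, Lyubich and Merenkov \cite{BLM16} proved that a postcritically finite carpet Julia set has only finitely many quasisymmetries, so it is not globally equivalent to a limit set. Qiu, Yang and Zeng \cite{QYZ19} extended this to semi-hyperbolic maps whose critical orbits do not accumulate on the boundaries of Fatou components. On the side of groups, Merenkov's rigidity theorem \cite{Mer14} excludes global equivalences when the limit set is a carpet and the group is convex cocompact.

Luo and Ntalampekos \cite{LN24} expected that carpet Julia sets and carpet limit sets admit no local equivalences either. Merenkov \cite{Mer26} recently proved this when the map is postcritically finite and the group is convex cocompact. This leaves two questions.

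(Q1) Does the local statement hold with no control on the critical orbits of the map, or on the ends of the hyperbolic manifold?

(Q2) Must the limit set be a carpet, or is it enough that it contains one?

\subsection{Statement of the main results}

Our first theorem answers (Q1) completely.

\begin{thm}\label{thm-carpet}
Let $\Gamma$ be a finitely generated Kleinian group whose limit set $\Lambda(\Gamma)$ is a carpet, and let $f$ be any rational map of degree at least two. Then there is no local equivalence from the Julia set $\MJ_f$ to $\Lambda(\Gamma)$.
\end{thm}

In particular, the conjecture of \cite{LLMM23} holds for all carpet limit sets of finitely generated groups. The next theorem answers (Q2) for geometrically finite groups.

\begin{thm}\label{thm-contain}
Let $\Gamma$ be a geometrically finite Kleinian group with $\Lambda(\Gamma)\neq\EC$. Suppose that $\Lambda(\Gamma)$ contains a carpet. Then, for every rational map $f$ of degree at least two, there is no local equivalence from $\MJ_f$ to $\Lambda(\Gamma)$.
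\end{thm}

Here $\Lambda(\Gamma)$ may have cut points, and it need not be connected. By the examples of \cite{LMM26,LN24}, the carpet cannot be dropped from the hypothesis. We do not treat geometrically infinite groups whose limit set contains a carpet without being one.

For convex cocompact groups, the hypothesis can be expressed through the Ahlfors regular conformal dimension.

\begin{cor}\label{cor-dim}
Let $\Gamma$ be convex cocompact with $\Lambda(\Gamma)\neq\EC$. If there is a local equivalence from some Julia set to $\Lambda(\Gamma)$, then the Ahlfors regular conformal dimension of $\Lambda(\Gamma)$ is at most one.
\end{cor}

Along the way we extend the local rigidity of \cite{Mer14} from convex cocompact groups to all finitely generated groups.

\begin{thm}\label{thm-rigid}
Let $\Gamma,\Gamma'$ be finitely generated Kleinian groups whose limit sets $\Lambda,\Lambda'$ are carpets. Let $\phi:V\to\EC$ be a local equivalence from $\Lambda$ to $\Lambda'$ with $V\cap\Lambda$ connected. Then $\phi|_{V\cap\Lambda}$ extends to a global equivalence $\Psi$ from $\Lambda$ to $\Lambda'$. Moreover, $\Psi|_\Lambda$ conjugates a finite index subgroup of $\Gamma$ to a finite index subgroup of $\Gamma'$.
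\end{thm}

\subsection{Outline of the proofs and organization of the article}

We use the scheme of \cite{QYZ19}, which builds on \cite{BLM16}. There a carpet is made round by Bonk's theorem, after the separation of its boundary curves has been deduced from a modulus bound. A quasisymmetry is then rescaled by the dynamics, and the rescaled maps are shown to stabilize. This gives a functional equation, which is continued along the carpet. We apply the uniformization and the rescaling on the side of the group. For this reason no expansion is required of the rational map.

The stabilization step in \cite{QYZ19} rests on porosity, which is not available for geometrically infinite groups. As in \cite{Mer14}, we rescale by group elements and identify the limits by the theorem of Bonk, Kleiner and Merenkov. However, we draw conclusions only along the boundary circles, where a Fuchsian lattice acts. We then fill in the disks by M\"obius transformations, as in the last step of the rigidity proofs of \cite{BLM16,QYZ19}.

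For Theorem \ref{thm-contain} we study the maximal subsets that no countable set can cut. A rational map sends these sets onto one another. In a limit set, they are the limit sets of the acylindrical pieces left after cutting the manifold along disks and annuli. Such hierarchies were used by Ha\"issinsky \cite{Hai15}, and these pieces give subgroups of the kind called carpet-quotient subgroups in \cite{HL26}.

In \S\ref{sec-prelim} we collect facts on Kleinian groups and uniformize carpet limit sets. In \S\ref{sec-rigid} we prove local rigidity and Theorem \ref{thm-rigid}. Sets without countable cuts are introduced in \S\ref{sec-robust}, and are identified inside limit sets in \S\ref{sec-blocks}. Theorems \ref{thm-carpet} and \ref{thm-contain} and Corollary \ref{cor-dim} are proved in \S\ref{sec-julia}.

\subsection{Notations}

The following conventions are used throughout.

$\bullet$ M\"obius transformations and quasiconformal maps preserve orientation. Diameters are spherical unless we say otherwise. Finite sets are countable.

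$\bullet$ $\HH^3$ is the ball model of hyperbolic space, $o$ is its center, and $\ol{\HH}{}^3=\HH^3\cup\EC$.

$\bullet$ $\Omega(\Gamma)=\EC\sm\Lambda(\Gamma)$, and $\Gamma_W$ is the stabilizer of $W$ in $\Gamma$.

$\bullet$ By Selberg's lemma, a finitely generated Kleinian group has a torsion-free subgroup of finite index, with the same limit set. We therefore assume that $\Gamma$ and $\Gamma'$ are torsion-free.

\section{Round uniformization of limit sets}\label{sec-prelim}

In this section we state the known results that we need, and show that every carpet limit set can be made round.

\subsection{Some known theorems}

\begin{thm}\label{known}
Let $\Gamma$ be a non-elementary finitely generated Kleinian group with $\Omega(\Gamma)\ne\emptyset$.

$(1)$ \textup{(\cite{Ahl64})} $\Omega(\Gamma)/\Gamma$ has finite hyperbolic area. Hence the components $W$ of $\Omega(\Gamma)$ fall into finitely many orbits, and each $\Gamma_W$ is finitely generated with limit set $\partial W$.

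$(2)$ \textup{(\cite{Ago04,CG06,Can93})} $\Lambda(\Gamma)$ has zero area.

$(3)$ \textup{(Thurston, see \cite{Mor84})} If $\Gamma$ is geometrically finite, then so are its finitely generated subgroups.
\end{thm}

A \emph{Schottky set} is the complement of a family of at least three disjoint open round disks. The disks are allowed to be tangent.

\begin{thm}[\cite{BKM09}]\label{BKM}
A quasiconformal homeomorphism of $\EC$ which maps a Schottky set of zero area onto a Schottky set agrees on it with a M\"obius transformation.
\end{thm}

Let $X$ be the Cayley graph of a group $G$ for a finite generating set. Give the length $(1+n)^{-2}$ to each edge at distance $n$ from the identity. The resulting path metric is the \emph{Floyd metric}. Its completion $X\cup\partial X$ is compact.

\begin{thm}[\cite{Flo80}]\label{Floyd}
If $G$ is a non-elementary geometrically finite Kleinian group, then the orbit map $g\mapsto g(o)$ extends continuously to a surjection $\partial X\to\Lambda(G)$. This surjection is two-to-one over the parabolic points of rank one, and one-to-one elsewhere.
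\end{thm}

\begin{lema}\label{paths}
Let $G$ be as in Theorem \ref{Floyd}, and let $x\in\Lambda(G)$ be non-parabolic. Every neighborhood $\MO$ of $x$ in $\ol{\HH}{}^3$ contains a neighborhood $\MO'$ with the following property. Any $g,h\in G$ with $g(o),h(o)\in\MO'$ are joined by a path in $X$ whose vertices $k$ all satisfy $k(o)\in\MO$.
\end{lema}

\begin{proof}
Let $\hat x\in\partial X$ be the unique point over $x$. By compactness, $g(o)\to x$ implies $g\to\hat x$. Two vertices close to $\hat x$ are joined by a path of small Floyd length, and this path stays close to $\hat x$. The lemma follows from the continuity of the orbit map.
\end{proof}

\subsection{Round groups}

\begin{lema}\label{three}
A M\"obius transformation preserving each of three disjoint round disks is the identity. Consequently, the M\"obius transformations preserving a Schottky set form a discrete group.
\end{lema}

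\begin{proof}
An invariant disk of an elliptic transformation contains one of its two fixed points. An invariant disk of a parabolic or loxodromic transformation has the fixed points on its boundary, and three disjoint disks cannot share a boundary point. This proves the first statement. A symmetry of a Schottky set which is close enough to the identity preserves three given complementary disks, which gives the second.
\end{proof}

We call a finitely generated Kleinian group $\Gamma$ \emph{round} if $\Omega(\Gamma)$ has at least three components and all of them are round disks. We refer to these as the \emph{disks of} $\Gamma$. There are infinitely many, and their diameters tend to zero. By Theorem \ref{known}, $\Lambda(\Gamma)$ is a Schottky set of zero area, and the stabilizer $\Gamma_D$ of each disk is a Fuchsian lattice.

Let $\Pi_D\subset\HH^3$ be the plane bounded by $\partial D$. Let $\widehat\Gamma$ be the discrete group of all M\"obius symmetries of $\Lambda(\Gamma)$. A \emph{cusp} of $\Gamma$ is a point of tangency of two disks, or a parabolic fixed point of some $\Gamma_D$. There are countably many cusps.

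\begin{lema}\label{round}
Let $\Gamma$ be round.

$(1)$ $\Gamma$ has finite index in $\widehat\Gamma$.

$(2)$ If $\infty$ is a cusp, then at most two disks are half-planes, and the others have uniformly bounded Euclidean diameters.

$(3)$ For each $R>0$, the points of $\HH^3$ lying within distance $R$ of three different planes $\Pi_D$ are at bounded distance from the orbit $\Gamma(o)$.
\end{lema}

\begin{proof}
(1) The index is the degree of the orbifold covering $\Omega(\Gamma)/\Gamma\to\Omega(\Gamma)/\widehat\Gamma$, whose source has finite area.

(2) If $\infty$ is a point of tangency, the other disks lie in a strip. If $\Gamma$ contains $z\mapsto z+1$, a bounded disk is disjoint from its translate, so its diameter is at most one.

(3) Modulo $\Gamma$, the point is within distance $R$ of $\Pi_D$, where $D$ is one of finitely many disks. Modulo $\Gamma_D$, either it lies in a fixed compact set, or it lies very high above one of finitely many cusps, placed at $\infty$ in the upper half-space model. By (2), a sufficiently high point is within distance $R$ of at most two planes.
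\end{proof}

\subsection{Uniformization of carpet limit sets}

\begin{prop}[Round uniformization]\label{uniform}
Let $\Gamma$ be finitely generated, and suppose that $\Lambda=\Lambda(\Gamma)$ is a carpet. Then there are a round group $\Gamma^*$ and a global equivalence $\Phi$ from $\Lambda$ to $\Lambda(\Gamma^*)$ such that $\Phi|_\Lambda$ conjugates $\Gamma$ to $\Gamma^*$.
\end{prop}

\begin{proof}
Let $W$ be a component of $\Omega(\Gamma)$. The group $\Gamma_W$ is finitely generated, and it preserves both sides of its limit set, the Jordan curve $\partial W$. By \cite{Mas70}, a quasiconformal homeomorphism $h$ of $\EC$ conjugates $\Gamma_W$ to a Fuchsian lattice $G$, with $h(W)=\EC\sm\ol\D$. Since there are finitely many orbits of components, the components of $\Omega(\Gamma)$ are uniform quasidisks.

Consider the sets $h(W')$, where $W'\neq W$ is another component. They are disjoint uniform quasidisks with closures in $\D$, and $G$ permutes them. Their stabilizers in $G$ are finite, hence trivial.

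We claim that their hyperbolic diameters in $\D$ are bounded. Suppose that one of them has hyperbolic diameter at least one, and move one of its points to $0$ by an automorphism of $\D$. It then has definite Euclidean diameter. Being a uniform quasidisk, it contains a round disk of definite radius, so it has definite hyperbolic area. Since $\D/G$ has finite area, only finitely many $G$-orbits are of this kind. The claim follows.

Thus the annuli $\EC\sm(\ol W\cup\ol{W'})$ have moduli bounded from below. The bound is uniform in $W$, because the modulus is M\"obius invariant. By \cite[Lemma 2.1]{QYZ19}, a lower bound on the modulus gives a lower bound on the relative distance
\[
\frac{\dist(\partial W,\partial W')}{\min\{\diam\partial W,\diam\partial W'\}}.
\]
Bonk's theorem \cite[Theorem 1.1]{Bon11} says that uniform quasicircles which bound disjoint closed Jordan domains, and whose relative distances are bounded from below, can all be made round by one quasiconformal homeomorphism $\Phi$ of $\EC$.

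The Schottky set $\Phi(\Lambda)$ has zero area. By Theorem \ref{BKM}, each $\Phi g\Phi^{-1}$ with $g\in\Gamma$ agrees on $\Phi(\Lambda)$ with a M\"obius transformation. These transformations form a group $\Gamma^*\cong\Gamma$, which is discrete by Lemma \ref{three}. It acts minimally on $\Phi(\Lambda)$, so this set is its limit set.
\end{proof}

\section{Local rigidity of round limit sets}\label{sec-rigid}

In this section $\Gamma$ and $\Gamma'$ are round groups with limit sets $\Lambda$ and $\Lambda'$, and $\phi:V\to\EC$ is a local equivalence from $\Lambda$ to $\Lambda'$. Let $\MM$ be the set of M\"obius transformations mapping $\Lambda$ onto $\Lambda'$. We do not yet know that it is non-empty.

\subsection{Rescaling by the group}

Choose representatives $D_1,\dots,D_k$ of the orbits of disks of $\Gamma$. Let $\Sigma\subset\Gamma$ be a finite symmetric set containing the identity and a generating set of each $\Gamma_{D_i}$. Let $F_0$ consist of three points in three different disks, and put $F=\bigcup_{s\in\Sigma}s(F_0)$.

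We say that $M\in\MM$ \emph{fits} $g\in\Gamma$ if $g(F)\subset V$ and, for every $z\in g(F)$, the points $\phi(z)$ and $M(z)$ lie in the same disk of $\Gamma'$. For $s\in\Sigma$, both $g(F)$ and $gs(F)$ contain $gs(F_0)$. Hence Lemma \ref{three} gives
\begin{equation}\label{adjacent}
\text{if $M$ fits $g$ and $M'$ fits $gs$ with $s\in\Sigma$, then $M=M'$.}
\end{equation}

\begin{lema}[Stabilization]\label{fit}
Every $x\in V\cap\Lambda$ has a neighborhood $\MO$ in $\ol{\HH}{}^3$ such that each $g\in\Gamma$ with $g(o)\in\MO$ is fitted by an element of $\MM$.
\end{lema}

\begin{proof}
Otherwise there are $g_n\in\Gamma$, none of them fitted, with $g_n(o)\to x$. We pass to subsequences freely. There is a point $r\in\Lambda$ such that $g_n\to x$ locally uniformly on $\EC\sm\{r\}$. So the uniformly quasiconformal maps $\phi\circ g_n$ are eventually defined on each compact subset of $\EC\sm\{r\}$.

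Choose M\"obius transformations $A_n$ such that $A_n\circ\phi\circ g_n$ fixes the three points of $F_0$. These maps converge locally uniformly on $\EC\sm\{r\}$ to a quasiconformal embedding. The limit extends to a quasiconformal homeomorphism $\psi$ of $\EC$.

Take three disks $E_1,E_2,E_3$ of $\Gamma$ whose closures miss $r$. For large $n$, the sets $\phi(g_n(E_j))$ are disks of $\Gamma'$, and their images under $A_n$ converge to $\psi(E_j)$. Hence $A_n^{-1}(o)$ stays at bounded distance from three different planes of $\Gamma'$. By Lemma \ref{round}(3), it stays at bounded distance from $\Gamma'(o)$. After changing $\psi$ by a M\"obius transformation, we may therefore assume that $A_n\in\Gamma'$.

Now $A_n\circ\phi\circ g_n$ sends points of $\Lambda$ to $\Lambda'$, and points outside $\Lambda$ to points outside $\Lambda'$. Since these embeddings converge to a homeomorphism, $\psi(\Lambda)=\Lambda'$. By Theorem \ref{BKM}, $\psi$ agrees on $\Lambda$ with some $M\in\MM$. Then $\psi$ and $M$ send each disk of $\Gamma$ to the same disk of $\Gamma'$.

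For $z\in F$ we have $A_n(\phi(g_n(z)))\to\psi(z)$, so this point eventually lies in the same disk as $M(z)$. Thus $A_n^{-1}Mg_n^{-1}\in\MM$ fits $g_n$ for large $n$, a contradiction.
\end{proof}

\subsection{Local equivalences are M\"obius away from the cusps}

\begin{prop}[Local rigidity]\label{local}
If $x\in V\cap\Lambda$ is not a cusp, then $\phi$ agrees with an element of $\MM$ on a neighborhood of $x$ in $\Lambda$.
\end{prop}

\begin{proof}
\textbf{Step 1.} We first work on the boundary circles. Let $\MO$ be given by Lemma \ref{fit}. For a disk $D$ in the orbit of $D_i$, consider the coset
\[
C_D=\{g\in\Gamma:g(D_i)=D\}.
\]
It is connected under right multiplication by elements of $\Sigma\cap\Gamma_{D_i}$. The points $g(o)$ with $g\in C_D$ lie at uniformly bounded distance from $\Pi_D$, and they accumulate at every point of $\partial D$.

If $D$ is small enough and close enough to $x$, then $\ol D\subset V$ and all these points lie in $\MO$. By \eqref{adjacent}, a single $M_D\in\MM$ fits every $g\in C_D$.

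Since $x$ is not a cusp, at most one disk $D$ has $x$ on its boundary, and $x$ is not parabolic for $\Gamma_D$. We apply Lemma \ref{paths} to $\Gamma_{D_i}$ and translate by an element of $C_D$. Together with \eqref{adjacent}, this shows that a single $M_D\in\MM$ fits every $g\in C_D$ with $g(o)$ close enough to $x$.

Let $y\in\partial D$, where in the second case $y$ is close to $x$. Choose $g_n\in C_D$ with $g_n(o)\to y$. We may assume that $g_n\to y$ locally uniformly off some point $r$. One of the three disks meeting $F_0$, say $E$ with $z\in E\cap F_0$, does not have $r$ in its closure. Then $g_n(E)$ shrinks to $y$, and $\phi(g_n(z))\in M_D(g_n(E))$. Therefore $\phi(y)=M_D(y)$.

\textbf{Step 2.} Let $V'$ be a round disk about $x$, so small that Step 1 applies to every disk $D$ of $\Gamma$ meeting $V'$. Define $\tilde\phi$ on $V'$ by
\[
\tilde\phi=\phi\ \text{ on }V'\cap\Lambda,\qquad \tilde\phi=M_D\ \text{ on }V'\cap D .
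\]
Two different disks of $\Gamma'$ cannot share a boundary arc. Hence $M_D(D)$ is the disk of $\Gamma'$ containing $\phi(V'\cap D)$, and it equals $\phi(D)$ for all $D$ with at most one exception. It follows that $\tilde\phi$ is injective. It is continuous by Step 1, since the diameters of the disks tend to zero.

Shrinking $V'$ and choosing coordinates, we may assume that $V'$ and its two images are bounded in $\C$. The function $\tilde\phi-\phi$ is continuous and vanishes on $\Lambda$. Its gradient is square integrable on $V'\sm\Lambda$, because both images have finite area. If $u$ is its real or imaginary part, the truncations $\operatorname{sign}(u)\max\{|u|-\epsilon,0\}$ vanish near $\Lambda$ and are bounded in $W^{1,2}(V')$. Letting $\epsilon\to0$, we get $\tilde\phi\in W^{1,2}(V')$.

Since $\Lambda$ has zero area, $\bar\partial\tilde\phi=0$ almost everywhere, so $\tilde\phi$ is holomorphic. It agrees with some $M_D$ on an open set, and hence on all of $V'$.
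\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rigid}]
By Proposition \ref{uniform}, we may assume that both groups are round. Let $Z$ be the set of points of $V\cap\Lambda$ at which the conclusion of Proposition \ref{local} fails. It is relatively closed and countable. Off $Z$, the element of $\MM$ which agrees with $\phi$ is unique and locally constant.

If $Z\neq\emptyset$, then it has an isolated point $x$. A carpet is locally connected and has no local cut points. So $x$ has a connected punctured neighborhood in $\Lambda$ which misses $Z$. There $\phi$ is a single element of $\MM$, and by continuity $x\notin Z$, a contradiction.

Hence $Z=\emptyset$, and $\phi$ agrees on the connected set $V\cap\Lambda$ with one $M\in\MM$. Since $M\widehat\Gamma M^{-1}=\widehat{\Gamma'}$, the last statement follows from Lemma \ref{round}(1).
\end{proof}

\section{Continua without countable cuts}\label{sec-robust}

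We now isolate the property of carpets which allows functional equations to be continued.

\subsection{Robust sets and blocks}

A \emph{countable cut} of a compact set $X$ is a pair $(A,B)$ of compact sets with $A\cup B=X$ and $A\cap B$ countable. It is \emph{trivial} if $A=X$ or $B=X$. A compact set with more than one point is \emph{robust} if all its countable cuts are trivial. A maximal robust subset of $X$ is a \emph{block} of $X$.

\begin{lema}\label{basic}
Carpets are robust. Moreover, let $S$ be a robust subset of a compact set $X$.

$(1)$ $S$ is connected, its non-empty relatively open subsets are uncountable, and $S\sm E$ is connected for every countable compact set $E$.

$(2)$ If $(A,B)$ is a countable cut of $X$, then $S$ meets exactly one of $A,B$ in an uncountable set, and is contained in that one.

$(3)$ The image of $S$ under a continuous map with countable fibers is robust.

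$(4)$ $S$ lies in a block of $X$. A block contains every robust subset of $X$ that meets it in an uncountable set.
\end{lema}

\begin{proof}
Let $(A,B)$ be a countable cut of a carpet in $\EC$. Collapsing the closure of each complementary component to a point gives a sphere \cite{Moo25}, and a sphere minus a countable set is connected. So the points of the carpet which lie neither in $A\cap B$ nor on a boundary curve form a connected set. This set lies in $A$ or in $B$, and it is dense. Hence the cut is trivial.

Statements (1)--(3) follow directly from the definition. For (4), let $K$ be the closure of the union of all robust subsets of $X$ meeting $S$ in an uncountable set. Let $(A,B)$ be a countable cut of $K$, with $S\subset A$. By (2), all these subsets lie in $A$, so $K=A$. Thus $K$ is robust, and it is clearly maximal. If $S$ is itself a block, then $K=S$, which gives the last assertion.
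\end{proof}

Let $K$ and $Y$ be compact sets. A map from a subset of $K$ to $Y$ is a \emph{chart at} $x$ if, near $x$, it is the restriction to $K$ of a local equivalence from $K$ to $Y$.

\begin{lema}[Blocks are mapped onto blocks]\label{onto}
Let $F$ be an iterate of a rational map $f$.

$(1)$ If $K$ is a block of $\MJ_f$, then so is $F(K)$. The map $F:K\to F(K)$ is a chart at all but countably many points.

$(2)$ If $B$ is a block of $\MJ_f$, then $F^{-1}(B)$ is the union of a countable set and finitely many blocks, each of which is mapped onto $B$.
\end{lema}

\begin{proof}
Let $B$ be a block, and let $E$ be a countable compact set containing the critical values of $F$. Then $F^{-1}(B\sm E)$ is a finite covering of the connected set $B\sm E$. So it has at most $\deg F$ components, each of which is relatively open and is mapped onto $B\sm E$. Choose $E$ so that the number of components is maximal, and call them $O_1,\dots,O_m$.

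We claim that each $\ol{O_i}$ is robust. Let $(A,A')$ be a countable cut of it, and put $E'=E\cup F(A\cap A')$. By maximality, $O_i\sm F^{-1}(E')$ is connected, so it lies in $A$ or in $A'$. It is dense in $O_i$ by Lemma \ref{basic}(1), because $O_i$ is locally homeomorphic to $B$. This proves the claim.

The block containing $\ol{O_i}$ has a robust image which contains $B$, and therefore equals $B$. This proves (2).

For (1), let $B$ be the block containing the robust set $F(K)$. If $O_i$ meets $K$, the intersection is relatively open in $K$, hence uncountable, and so $O_i\subset K$. Thus $K\sm F^{-1}(E)$ is a non-empty union of sets $O_i$. It follows that $F(K)=B$, and that $F:K\to B$ is a chart at every point of this union.
\end{proof}

\subsection{An identity principle}

\begin{lema}[Continuation of functional equations]\label{identity}
Let $K$ be the limit set of a round group, and assume that $K$ is robust. Let $Y\subset\EC$ be compact. Let $P_1,P_2$ be continuous maps from the complement of a finite subset of $K$ to $Y$, which are charts at all but countably many points. If $P_1=P_2$ on a non-empty open subset of $K$, then $P_1=P_2$ wherever both are defined.
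\end{lema}

\begin{proof}
Let $O$ be the set of points of $K$ near which $P_1=P_2$. Suppose that $x\in\ol O$ is not a cusp and that both maps are charts at $x$. Then $P_1(x)=P_2(x)$, and $P_2^{-1}\circ P_1$ is near $x$ the restriction of a local equivalence from $K$ to itself. By Proposition \ref{local}, it is M\"obius near $x$. It is the identity on a non-empty open subset of that neighborhood, so $x\in O$.

Therefore $(\ol O,K\sm O)$ is a countable cut of $K$. Since $O\neq\emptyset$, we get $\ol O=K$.
\end{proof}

\section{Blocks of geometrically finite limit sets}\label{sec-blocks}

In this section we show that the blocks of a geometrically finite limit set are round limit sets, up to quasiconformal maps.

\subsection{Robust sets and splittings}

\begin{lema}\label{split}
Let $G$ be a non-elementary geometrically finite Kleinian group. Suppose that $G$ acts on a simplicial tree $T$ without inversions, with finitely many orbits of edges, and with trivial or cyclic edge stabilizers. Then every robust set $S\subset\Lambda(G)$ lies in $\Lambda(G_v)$ for some vertex $v$.
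\end{lema}

\begin{proof}
Let $X$ be a Cayley graph of $G$. Let $\tau:X\to T$ be an equivariant map sending vertices to vertices and edges to geodesics. If $m$ is a vertex or the midpoint of an edge of $T$, then $\tau^{-1}(m)$ meets only finitely many $G_m$-orbits of edges of $X$. Lemma \ref{paths} therefore gives the following.

\smallskip
$(*)$ If $x\in\Lambda(G)\sm\Lambda(G_m)$ is not parabolic, then the points $\tau(g)$, for all $g$ with $g(o)$ close enough to $x$, lie in one component of $T\sm\{m\}$.
\smallskip

For an oriented edge $e$, let $m_e$ be its midpoint and let $T_e$ be the component of $T\sm\{m_e\}$ into which it points. Let $\Lambda_e$ be the set of accumulation points of $\{g(o):\tau(g)\in T_e\}$, and let $\bar e$ be the reversed edge. By $(*)$, $(\Lambda_e,\Lambda_{\bar e})$ is a countable cut of $\Lambda(G)$. Call $e$ \emph{positive} if $S\subset\Lambda_e$. Exactly one of $e,\bar e$ is positive. Following positive edges, we arrive at one of two cases.

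\textbf{Case 1}: All the edges pointing into some vertex $v$ are positive. Suppose that $x\in S\sm\Lambda(G_v)$ is not parabolic. By $(*)$, there is an edge $e$ leaving $v$ with $x\notin\Lambda_{\bar e}$. This is impossible, since $\bar e$ is positive. So the relatively open set $S\sm\Lambda(G_v)$ is countable, and hence empty.

\textbf{Case 2}: There is an infinite ray of positive edges $e_1,e_2,\dots$. Put $Y_n=\tau^{-1}(m_{e_n})$ and $X_n=Y_n\cup\tau^{-1}(T_{e_n})$. The word distance from the identity to $X_n$ tends to infinity.

A quasigeodesic of $X$ whose least distance from the identity is $d$ has Floyd length $O(1/d)$, with a constant depending only on its quasigeodesic constants. Indeed, its points at parameter distance $t$ from a closest point are at distance at least a constant times $d+t$ from the identity, once $d$ is large.

The set $Y_n$ is at uniformly bounded Hausdorff distance from a coset of one of finitely many edge stabilizers. Cyclic subgroups of $G$ are undistorted, because $G$ is hyperbolic relative to its virtually abelian cusp subgroups. So any two points of $Y_n$ are joined by a uniform quasigeodesic that stays near $Y_n$. Hence the Floyd diameter of $Y_n$ tends to zero.

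A geodesic joining two points of $X_n$ either stays in $X_n$, or has initial and final segments in $X_n$ that end on $Y_n$. So the Floyd diameter of $X_n$ also tends to zero. By Theorem \ref{Floyd}, $\diam\Lambda_{e_n}\to0$. This contradicts $S\subset\Lambda_{e_n}$, so Case 2 does not occur.
\end{proof}

\subsection{The structure of the blocks}

\begin{prop}[Blocks of a limit set]\label{blocks}
Let $\Gamma$ be non-elementary and geometrically finite, with $\Lambda=\Lambda(\Gamma)\neq\EC$.

$(1)$ Each block of $\Lambda$ is globally equivalent to the limit set of a round group.

$(2)$ For each $\epsilon>0$, only finitely many blocks have diameter at least $\epsilon$.
\end{prop}

\begin{proof}
\textbf{Step 1.} Let $N$ be the compact orientable irreducible $3$-manifold with interior $\HH^3/\Gamma$. If $\partial N$ is compressible, cut $N$ along an essential disk. Otherwise, cut $N$ along an essential annulus, if there is one. Repeat this with each resulting piece.

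We check that the process stops. A piece which is not a ball has Euler characteristic $\chi\le0$. When we pass from a piece to one of its own pieces, $\chi$ does not decrease, and it increases if the cut was along a disk. So a nested sequence of pieces involves only finitely many disks. The annuli are cut in manifolds with incompressible boundary, so they are boundary-incompressible. By Haken's finiteness theorem \cite[Theorem IV.7]{Jac80}, a Haken manifold admits no infinite sequence of successive cuts along incompressible, boundary-incompressible surfaces that are neither disks nor boundary parallel. Hence every nested sequence of pieces is finite, and the process stops. (See \cite{LT17} for the group-theoretic counterpart.)

Each terminal piece is a ball, or has incompressible boundary and no essential annuli. Let $H_1,\dots,H_l<\Gamma$ be the fundamental groups of the terminal pieces of the second kind.

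The groups of all the pieces are geometrically finite by Theorem \ref{known}(3). Each cut splits one of them over a trivial or cyclic subgroup. Applying Lemma \ref{split} repeatedly, we see that every robust subset of $\Lambda$ lies in $g(\Lambda(H_i))$ for some $g\in\Gamma$ and some $i$.

\textbf{Step 2.} Let $H=H_i$, and let $N'$ be the corresponding piece. It lifts to a compact core of $\HH^3/H$. By the uniqueness of cores \cite{MMS85}, $\HH^3/H$ is homeomorphic to the interior of $N'$. The manifold $N'$ is atoroidal and acylindrical. It has a boundary component which is not a torus, because $\Lambda(H)\neq\EC$.

By Thurston's hyperbolization theorem \cite{Mor84}, $N'$ minus its torus boundary components has a hyperbolic metric of finite volume with compact totally geodesic boundary. Its holonomy group $H_0\cong H$ has no parabolic points of rank one, and $\Lambda(H_0)$ is a carpet. We apply Theorem \ref{Floyd} to $H_0$ and to $H$, with the same Cayley graph. This gives a continuous surjection $\Lambda(H_0)\to\Lambda(H)$ which is at most two-to-one. By Lemma \ref{basic}, $\Lambda(H)$ is robust. Together with Step 1, this shows that every block of $\Lambda$ has the form $g(\Lambda(H_i))$.

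Since $N'$ is acylindrical, so is the pared manifold of $H$. By \cite[Corollary 4.3]{McM90}, an acylindrical geometrically finite group is quasiconformally conjugate to a group whose convex core has totally geodesic boundary. That group is round. This proves (1).

\textbf{Step 3.} Suppose that $\diam g(\Lambda(H))\ge\epsilon$. Then $g^{-1}(o)$ lies within a distance $R(\epsilon)$ of the convex hull of $\Lambda(H)$. The injectivity radius of $\HH^3/H$ at $g^{-1}(o)$ is at least that of $\HH^3/\Gamma$ at $o$. Since $H$ is geometrically finite, these two conditions confine $g^{-1}(o)$ to a compact set modulo $H$. So $g$ belongs to one of finitely many cosets in $\Gamma/H$. This proves (2).
\end{proof}

\section{Comparison with Julia sets}\label{sec-julia}

In this section $f$ is an arbitrary rational map of degree at least two, and $\MJ=\MJ_f$. We use two standard facts. Repelling periodic points are dense in $\MJ$. Also, if $S$ is a non-empty relatively open subset of $\MJ$, then $f^n(S)=\MJ$ for all large $n$.

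\subsection{Limit sets without countable cuts}

We extend a local equivalence by a Poincar\'e function, and then study its deck transformations. This device goes back to Ritt's work on commuting rational maps.

\begin{prop}\label{no-robust}
Let $\Gamma$ be a round group whose limit set $\Lambda$ is robust. Then there is no local equivalence from $\MJ$ to $\Lambda$.
\end{prop}

\begin{proof}
Suppose that $\xi:U\to\EC$ is one. After replacing $f$ by an iterate, there is a repelling fixed point $p\in U$. We may assume that $\xi(p)=0$.

\textbf{Step 1.} We claim that $0$ is not a cusp. Choose a small disk $E$ of $\Gamma$, close to $0$, with $0\notin\ol E$. Let $W_k$ be the image of $\xi^{-1}(E)$ under the branch of $f^{-k}$ fixing $p$. The sets $W_k$ shrink to $p$, and $\diam W_k\ge c\,\dist(p,W_k)$ for some $c>0$. Since $\xi$ is quasisymmetric near $p$, the sets $\xi(W_k)$ satisfy such an inequality at $0$. They are disks of $\Gamma$. If $0$ were a cusp, Lemma \ref{round}(2) would give $\diam\xi(W_k)=O(\dist(0,\xi(W_k))^2)$. This proves the claim.

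By Proposition \ref{local}, $\xi\circ f\circ\xi^{-1}$ agrees on $\Lambda$ near $0$ with some $\gamma\in\widehat\Gamma$. As $p$ is repelling, there is a neighborhood of $0$ containing no full forward $\gamma$-orbit of a point of $\Lambda\sm\{0\}$. So $\gamma$ is neither elliptic nor parabolic, and $0$ is its repelling fixed point. We normalize so that $\gamma(z)=\lambda z$ with $|\lambda|>1$.

\textbf{Step 2.} Define $P:\Lambda\sm\{\infty\}\to\MJ$ by
\[
P(x)=f^n\circ\xi^{-1}\circ\gamma^{-n}(x)\quad\text{for all large }n .
\]
This map is well defined, continuous and surjective, and it is injective near $0$. It satisfies $P\circ\gamma=f\circ P$. Let $Z$ be the countable set formed by the cusps and by the points at which $P$ is not a chart.

Choose $y\in\MJ\sm P(Z\sm\{\infty\})$ which is not a critical value of $f$. It has two distinct preimages under $f$, say $P(x_1)$ and $P(x_2)$. Then $u_1=\gamma(x_1)$ and $u_2=\gamma(x_2)$ are distinct points of $P^{-1}(y)$, and they lie outside $Z$. By Proposition \ref{local}, the branch of $P^{-1}\circ P$ sending $u_1$ to $u_2$ agrees near $u_1$ with some $\beta\in\widehat\Gamma\sm\{\mathrm{id}\}$. Lemma \ref{identity} gives
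\begin{equation}\label{deck}
P\circ\beta=P\quad\text{on }\Lambda\sm\{\infty,\beta^{-1}(\infty)\}.
\end{equation}

\textbf{Step 3.} Suppose that $\beta(\infty)\ne\infty$. By \eqref{deck}, $P$ has a limit at $\infty$. Then $f^n\circ P=P\circ\gamma^n$ converges uniformly to a constant on each compact subset of $\Lambda\sm\{0,\infty\}$. So $f^n$ converges uniformly to a constant on a non-empty open subset of $\MJ$, which is impossible.

Hence $\beta(\infty)=\infty$. In a discrete group, an element fixing one fixed point of a loxodromic element also fixes the other \cite[Theorem 5.1.2]{Bea83}. So $\beta(0)=0$. Since $P$ is injective near $0$, \eqref{deck} forces $\beta=\mathrm{id}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-carpet}]
By Proposition \ref{uniform}, $\Lambda(\Gamma)$ is globally equivalent to the limit set of a round group. That set is a carpet, so it is robust by Lemma \ref{basic}. Now apply Proposition \ref{no-robust}.
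\end{proof}

\subsection{Limit sets containing a carpet}

The next lemma takes the place of an expansion hypothesis on $f$.

\begin{lema}\label{large}
There is $\delta>0$, depending only on $f$, with the following property. Let $K$ be the limit set of a round group. Let $\Xi$ be a topological embedding of a neighborhood of $K$ into $\EC$, with $\Xi(K)\subset\MJ$. Then every non-empty relatively open set $S\subset K$ satisfies
\[
\limsup_{n\to\infty}\ \diam f^n(\Xi(S))\ge\delta .
\]
\end{lema}

\begin{proof}
Choose $\delta$ so small that sets of diameter at most $\delta$ have $f$-images of diameter less than one, the sphere having radius one. An open set of diameter less than one has the same diameter as its boundary.

Each boundary circle of $K$ is nowhere dense in $K$. By Baire's theorem, there is $y\in S$ lying on none of them. Let $\Delta$ be a small round disk about $y$. Remove from $\Delta$ the closures of all complementary disks of $K$ that meet $\partial\Delta$. What remains is an open neighborhood of $y$, whose boundary lies in $K\cap\ol\Delta\subset S$. Let $O$ be its image under $\Xi$.

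Suppose that $\diam f^n(\Xi(S))\le\delta$ for all $n\ge m$. Take $\Delta$ so small that $\diam f^m(O)\le\delta$. Since $\partial f^n(O)\subset f^n(\partial O)\subset f^n(\Xi(S))$, induction gives $\diam f^n(O)\le\delta$ for all $n\ge m$. Then the iterates are normal on $O$, although $\Xi(y)\in O\cap\MJ$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-contain}]
Suppose that $\xi:U\to\EC$ is a local equivalence from $\MJ$ to $\Lambda=\Lambda(\Gamma)$. Since $\Lambda$ contains a carpet, it has a block. If $\Lambda$ is itself robust, Propositions \ref{blocks}(1) and \ref{no-robust} give a contradiction. So assume that $\Lambda$ has a non-trivial countable cut $(A,B)$.

\textbf{Step 1.} We show that $\MJ$ has only finitely many large blocks. Recall that the pairs of fixed points of loxodromic elements are dense in $\Lambda\times\Lambda$. Take such an element with repelling point outside $A$ and attracting point in $\xi(U)$. After applying a high power of it to the cut, we may assume that $A\subset\xi(U)$. In the same way, any block of $\Lambda$ can be moved into the non-empty open set $\Lambda\sm B\subset A$. So $A$ contains a block.

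The sets $Z=\xi^{-1}(A)$ and $\MJ\sm\xi^{-1}(\Lambda\sm B)$ form a countable cut of $\MJ$. By Lemma \ref{basic}(2), a block of $\MJ$ meeting $Z$ in an uncountable set lies in $Z$. The same holds for $\Lambda$ and $A$. Therefore $\xi$ gives a bijection between the blocks of $\MJ$ in $Z$ and the blocks of $\Lambda$ in $A$.

Since $Z$ has non-empty interior in $\MJ$, we have $f^N(Z)=\MJ$ for some $N$. For any block $L$ of $\MJ$, the set $Z\cap f^{-N}(L)$ is uncountable. By Lemma \ref{onto}(2), $L$ is the image under $f^N$ of a block contained in $Z$. The map $f^N\circ\xi^{-1}$ is uniformly continuous on $A$. By Proposition \ref{blocks}(2), for each $\epsilon>0$ only finitely many blocks of $\MJ$ have diameter at least $\epsilon$.

\textbf{Step 2.} We derive a functional equation. Fix a block $L_0\subset Z$. By Proposition \ref{blocks}(1), $L_0=\Xi(K)$, where $K$ is the limit set of a round group $H$, and $\Xi$ is a quasiconformal embedding of a neighborhood of $K$. The set $K$ is robust.

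By Lemma \ref{onto}(1), the sets $f^n(L_0)$ are blocks. By Lemma \ref{large}, their diameters do not tend to zero. By Step 1, there are $a\ge1$ and $q\ge1$ with $f^a(L_0)=f^{a+q}(L_0)$. Call this block $L$, and put $P=f^a\circ\Xi|_K$.

By Lemma \ref{onto}(1), $P$ and $f^q\circ P$ map $K$ onto $L$, and they are charts at all but countably many points. Choose $x,x'\in K$ with $f^q(P(x))=P(x')$, such that $f^q\circ P$ is a chart at $x$, $P$ is a chart at $x'$, and $x$ is not a cusp. By Proposition \ref{local}, the branch of $P^{-1}\circ f^q\circ P$ sending $x$ to $x'$ agrees near $x$ with some $\gamma\in\widehat H$. Lemma \ref{identity} then gives
\begin{equation}\label{functional}
f^q\circ P=P\circ\gamma\quad\text{on }K .
\end{equation}

\textbf{Step 3.} If $\gamma$ has finite order $k$, then $f^{qk}$ is the identity on the infinite set $L$. This is impossible, since $\deg f\ge2$.

Otherwise $\gamma$ is parabolic or loxodromic, because $\widehat H$ is discrete. Then $\gamma^j$ converges uniformly to a constant on some non-empty relatively open set $S\subset K$. By \eqref{functional}, $\diam f^{a+jq}(\Xi(S))\to0$ as $j\to\infty$. By the uniform continuity of $f$, $\diam f^n(\Xi(S))\to0$ as $n\to\infty$. This contradicts Lemma \ref{large}, and the theorem is proved.
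\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-dim}]
We may assume that $\Gamma$ is non-elementary. By Theorem \ref{thm-contain}, $\Lambda(\Gamma)$ contains no carpet. Consider the groups $H_i$ in the proof of Proposition \ref{blocks}. They have no parabolic elements, so the map from a carpet onto $\Lambda(H_i)$ in Step 2 of that proof is a homeomorphism. Hence there are no such groups. Thus $\Gamma$ can be reduced to trivial groups by finitely many splittings over trivial or cyclic subgroups.

Carrasco and Mackay \cite{CM22} proved the following. Suppose that a hyperbolic group which is not virtually free splits over elementary subgroups. Then the Ahlfors regular conformal dimension of its boundary is the maximum of $1$ and the corresponding dimensions for the infinite vertex groups. For a virtually free group this dimension is zero. The limit set of a convex cocompact group is quasisymmetrically equivalent to its boundary, so the corollary follows by induction on the splittings.
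\end{proof}

\end{document}
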